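\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\crk}{\operatorname{crk}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\VRep}{\operatorname{VRep}}
\newcommand{\IH}{\operatorname{IH}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sD}{\mathsf{D}}
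\newcommand{\sX}{\mathsf{X}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sh}{\mathsf{h}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\Large\bf An upper bound theorem for equivariant\\[3pt]
Kazhdan-Lusztig polynomials of matroids}\\

{\small
\begin{quote}
\noindent{\em Abstract.}
We prove Gedeon's conjecture: each coefficient of the equivariant Kazhdan-Lusztig polynomial
of an arbitrary matroid embeds in the representation that Gedeon, Proudfoot, and Young computed for the uniform
matroid of the same rank and size. We determine the case of equality, and we prove the corresponding bounds
for the $Z$-polynomial and the inverse Kazhdan-Lusztig polynomial.
We also show that the equivariant characteristic polynomial need not be log concave.
\end{quote}}

\section{Introduction}
Let $M$ be a loopless matroid of rank $d$ on a set $E$ of $m+d$ elements, and let $W$ be a finite group acting on $M$.
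Gedeon, Proudfoot, and Young \cite{GPY} associated with these data a polynomial $P^W_M(t)=\sum_i C^W_{M,i}\,t^i$
whose coefficients are virtual representations of $W$, refining the Kazhdan-Lusztig polynomial of \cite{EPW}.
Their main result \cite[Theorem 3.1]{GPY} concerns the uniform matroid $U_{m,d}$ with its action of $S_{m+d}$.
It says that, for $i>0$, the coefficient of $t^i$ is
\begin{equation}\label{uniform}
C_{m,d,i}\;:=\bigoplus_{b=1}^{\min(m,d-2i)}V[d+m-2i-b+1,\,b+1,\,2^{i-1}],
\end{equation}
where $V[\la]$ denotes a Specht module. Braden, Huh, Matherne, Proudfoot, and Wang \cite{BHMPW} later showed that
$C^W_{M,i}$ is an honest representation for every $M$.

Our aim is to extend Equation \eqref{uniform} to all matroids, in the form of a sharp bound:
{\em $C^W_{M,i}$ is always isomorphic to a $W$-subrepresentation of $C_{m,d,i}$} (Theorem \ref{main}).
This was conjectured by Gedeon; the numerical statement appears in \cite[Conjecture 1.1]{LNR} and the
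equivariant one in \cite[Conjecture 1.6]{KNPV}. The numerical statement was known for sparse paving matroids \cite{LNR},
paving matroids \cite{FNV}, and matroids of corank 2 \cite{FS}. The equivariant statement was known for $i\leq 1$ and for
paving matroids \cite{KNPV}. To our knowledge, the general case was open even for the trivial group.
The proof gives three further results.

\begin{itemize}
\item {\bf Equality:} If the bound is attained for a single $i$ with $0<i<d/2$, then $M$ is uniform (Theorem \ref{main}).
\item {\bf A sharper bound:} The representation $C^W_{M,i}$ is bounded by an explicit sum over the independent sets of $M$
(Proposition \ref{bound}). For uniform matroids this bound is an equality, and we recover Equation \eqref{uniform}.
\item {\bf Related polynomials:} Uniform matroids also maximize the equivariant $Z$-polynomial and the equivariant inverse
Kazhdan-Lusztig polynomial (Theorem \ref{related}).
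\end{itemize}

A stronger conjecture asserts that Kazhdan-Lusztig polynomials are monotone under all rank-preserving
weak maps; see \cite[Section 8.4]{EMPV}. We settle the case in which the source of the weak map is uniform, but not the general case.

Section \ref{sec:def} states the results that we need from \cite{BHMPW} and proves three lemmas.
Section \ref{sec:main} contains the main theorem and its proof, which has two steps. We first use the Hodge-Riemann relations to
bound $C^W_{M,i}$ by an alternating sum. We then recognize that sum as the Euler characteristic of a piece of a
free resolution of Eisenbud, Fl\o ystad, and Weyman \cite{EFW}. Section \ref{sec:related} deals with the related polynomials.

A numerical inequality between matroid invariants does not automatically lift to representations, and Section \ref{sec:elc}
illustrates this point. It was conjectured in \cite[Conjecture 5.3]{GPY} that the equivariant characteristic polynomial and the equivariant
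Kazhdan-Lusztig polynomial are both log concave. Cheng and Liu \cite{CL} disproved the second statement. We disprove the first
(Proposition \ref{counter}), which is true for the trivial group \cite{AHK}.

\section{Definitions and lemmas}\label{sec:def}
All matroids are loopless. All vector spaces are real, and we complexify when passing to the ring $\VRep(W)$ of virtual representations.
For Laurent polynomials $f$ and $g$ over $\VRep(W)$, we write $f\leq g$ if every coefficient of $g-f$ is an honest representation.
When $W$ permutes a set of indices $x$ and each $f_x$ is defined over the stabilizer $W_x$, the symbol $\sum_x f_x$ means the sum of
$\Ind_{W_x}^W f_x$ over orbit representatives.

We write $M|F$ and $M/F$ for the restriction to and the contraction by a flat $F$, and $\bar K$ for the closure of a set $K$.
The independence complex of a matroid is shellable \cite{Bj}. Its augmented chain complex, which we always index by cardinality,
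therefore has homology only in degree $\rk M$. We denote this homology by $h_M$.

\subsection{Convolution}
An {\bf invariant} $f$ assigns to each equivariant matroid $W\curvearrowright M$ a Laurent polynomial $f_M$ over $\VRep(W)$,
compatibly with isomorphisms and with pullback along group homomorphisms. As in \cite{Pr}, we put
$$(f*g)_M:=\sum_{F\text{ a flat}} f_{M|F}\otimes g_{M/F}.$$
The character of this sum at $w\in W$ is a sum over the flats fixed by $w$, so the product is associative.
Its unit $\delta$ is $1$ on the empty matroid and $0$ on all others. If $f,g\geq 0$, then $f*g\geq 0$.

Recall that $P^W_M(t)=1$ when $d=0$, and that $\deg P^W_M(t)<d/2$ otherwise.
Let $Z^W_M(t)=\sum_F t^{\rk F}P^{W_F}_{M/F}(t)$ be the {\bf equivariant $Z$-polynomial} \cite{PXY}, and let $Q^W_M(t)$ be the
{\bf equivariant inverse Kazhdan-Lusztig polynomial} \cite{GX,Pr}. We use the normalizations
$$\sP(v)_M:=v^dP^W_M(v^{-2}),\qquad \sQ(v)_M:=v^dQ^W_M(v^{-2}),\qquad \sZ(v)_M:=v^dZ^W_M(v^{-2}).$$
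The defining property of $\sQ$ is that $\sQ(z)$ is the convolution inverse of $\sP(-z)$.
Both $\sP$ and $\sQ$ are polynomials, with $\sP(0)=\sQ(0)=\delta$.
Since $\sZ(v)_M=\sum_F v^{-\rk F}\sP(v)_{M/F}$, we have
\begin{equation}\label{ZQ}
\big(\sZ(-z)*\sQ(z)\big)_M=(-z)^{-d}.
\end{equation}
Since $\sP(v)*\sQ(z)-\delta$ vanishes at $v=-z$, there is a polynomial invariant $\sN$ such that
\begin{equation}\label{Ndef}
\sP(v)*\sQ(z)=\delta+(v+z)\,\sN(v,z).
\end{equation}
We write $\sQ(z)=\sum_j\sQ_jz^j$ and $\sN(v,z)=\sum_r\sN_r(v)z^r$. Note that $\sN_0(v)=(\sP(v)-\delta)/v$.

\subsection{Intersection cohomology}
The graded M\"obius algebra of $M$ has a basis $\{y_F\}$ indexed by flats, where $y_Fy_G$ is $y_{F\vee G}$ if the ranks add and zero otherwise.
Let $\fm$ be its maximal ideal. For $e\in E$, let $y_e$ be the basis element of the flat spanned by $e$.
Then $y_K:=\prod_{e\in K}y_e$ is the basis element of $\bar K$ if $K$ is independent, and zero otherwise.
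(The letter $F$ will always indicate a basis element and the letter $K$ a product.) Put $\ell:=\sum_{e\in E}y_e$.

Let $\IH(M)$ be the intersection cohomology module of \cite{BHMPW}. It is a graded module over this algebra with a compatible action of $W$,
and it has a $W$-invariant symmetric pairing $\langle\,,\rangle$ for which each $y_e$ is self-adjoint.
The four parts of the next theorem come from Theorem 1.6, Sections 2 and 6, Theorem 1.9, and Section 8 of \cite{BHMPW}, respectively.

\begin{theorem}[\cite{BHMPW}]\label{input}
The following statements hold for every equivariant matroid.
\begin{enumerate}
\item The pairing between $\IH^k(M)$ and $\IH^{d-k}(M)$ is perfect. For $k\leq d/2$, multiplication by $\ell^{d-2k}$ is an isomorphism between
these spaces, and $(-1)^k\langle x,\ell^{d-2k}x\rangle$ is positive definite on the kernel of $\ell^{d-2k+1}$ in $\IH^k(M)$.
\item For each flat $F$, there are $W_F$-equivariant isomorphisms $y_F\IH^k(M)\cong\IH^k(M/F)$. They commute with $y_e$ for $e\notin F$, and they
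identify the pairing on $\IH(M/F)$ with $\langle y_Fx,y_Fx'\rangle_F:=\langle y_Fx,x'\rangle$.
\item The graded representations $\IH(M)/\fm\IH(M)$ and $\IH(M)$ have classes $P^W_M(t)$ and $Z^W_M(t)$.
\item We have $\sQ\geq 0$. If $d>0$, there is an exact complex $R^\bullet$ of graded representations of $W$
(the stalk of the small Rouquier complex at the empty flat) in which $R^j$ has class
$$\sum_F t^{(\crk F-j)/2}\,P^{W_F}_{M|F}(t)\otimes(\sQ_j)_{M/F}.$$
\end{enumerate}
\end{theorem}

Our first lemma extends the nonnegativity of $\sP$ and $\sQ$.

\begin{lemma}\label{Npos}
We have $\sN\geq 0$.
\end{lemma}

\begin{proof}
We may assume that $d>0$. Let $R^j_k$ be the degree $k$ part of $R^j$, and let $B^j_k\subset R^j_k$ be the image of the differential.
Exactness gives $R^j_k=B^j_k+B^{j+1}_k$ in $\VRep(W)$, so
\[\big(\sP(v)*\sQ(z)\big)_M=\sum_{j,k}R^j_k\,v^{d-2k-j}z^j=(v+z)\sum_{j,k}B^j_k\,v^{d-2k-j}z^{j-1}.\qedhere\]
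\end{proof}

Put $I_F:=y_F\IH(M)/\fm\, y_F\IH(M)$. By Theorem \ref{input}, this has class $t^{\rk F}P^{W_F}_{M/F}(t)$.
Consider the complex $G(M)$ with terms
$$G_k(M):=\bigoplus_{|K|=k}\wedge^k\R^K\otimes y_K\IH(M),$$
whose differential is the simplicial boundary tensored with the inclusions $y_K\IH(M)\subset y_{K\smallsetminus e}\IH(M)$.

\begin{lemma}\label{stalk}
As graded representations of $W$, we have $H_k(G(M))\cong\bigoplus_{\rk F=k}h_{M|F}\otimes I_F$.
\end{lemma}

\begin{proof}
For $K$ independent, filter $y_K\IH(M)$ by letting the $r^{\text{th}}$ step be the sum of $y_F\IH(M)$ over the flats $F\supset K$ of rank at least $r$.
The direct sum of $I_F$ over the flats $F\supset K$ of rank $r$ surjects onto the $r^{\text{th}}$ graded piece. These surjections are isomorphisms, because
$$\dim y_K\IH(M)=Z_{M/\bar K}(1)=\sum_{F\supset K}\dim I_F.$$
The differential respects the filtration, and the associated graded complex is the direct sum over $F$ of $I_F$ tensored with
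the chain complex of the independence complex of $M|F$. Thus the $r^{\text{th}}$ graded piece has homology only in degree $k=r$.
The later differentials of the spectral sequence raise $r$ and lower $k$, so they vanish.
\end{proof}

\subsection{Lefschetz complexes}
Let
$$\cA f:=\frac{f(z)-f(z^{-1})}{z-z^{-1}},\qquad \chi_j:=\cA z^j,\qquad \Pi:=(1+vz)(1+vz^{-1}).$$
Thus $\chi_j$ is the character of the irreducible representation of $\SL$ of dimension $j$, and $\chi_0=0$.
An {\bf $\SL$-character} is a sum $\sum_{j\geq1}A_j\chi_j$ with all $A_j\geq 0$ in $\VRep(W)$. Products of $\SL$-characters are $\SL$-characters.
If $X$ is a representation of $W$ graded by weights, we write $X(z)$ for its weight generating function.

A {\bf Lefschetz complex} is a finite complex $\cdots\to X_1\to X_0$ of finite dimensional representations of $\SL\times W$ whose differential
raises weights by 1 and commutes with $W$ and with the raising operator $L$.
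Let $B_n\subset X_n$ denote the boundaries, and let $H_n$ denote the homology.

\begin{lemma}\label{lefschetz}
Let $X$ be a Lefschetz complex.
\begin{enumerate}
\item There are $\SL$-characters $\alpha_n$ and $\beta_n$ with $B_n(z)=\alpha_n+z\beta_n$.
\item If $H_n(z)=\sum_{r\geq0}H_{n,r}z^{-r}$ for all $n$, then
$$\sum_nX_n(z)v^n=\Pi\sum_n\alpha_nv^n+\sum_{n,r}(\chi_{r+1}+v\chi_r)H_{n,r}v^n.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose each $W$-multiplicity space of $B_n$ into homogeneous Jordan strings for $L$.
Since $B_n\subset X_n$, the operator $L^k$ is injective in weight $-k$, so every string is centered at a weight $\geq 0$.
Since $B_n$ is a quotient of $X_{n+1}$ with the weights raised by 1, the operator $L^k$ maps weight $1-k$ onto weight $1+k$,
so every string is centered at a weight $\leq 1$. The centers are integers, and this proves (1).

For (2), we have
$$X_n(z)=B_n(z)+H_n(z)+z^{-1}B_{n-1}(z)=\alpha_n+z\beta_n+H_n(z)+z^{-1}\alpha_{n-1}+\beta_{n-1}.$$
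Applying $\cA$, which kills $X_n(z)$, we find that $\beta_n=\alpha_{n-1}+\sum_rH_{n,r}\chi_r$.
Substituting this and using $z\chi_r+z^{-r}=\chi_{r+1}$, we obtain
\[X_n(z)=\alpha_n+(z+z^{-1})\alpha_{n-1}+\alpha_{n-2}+\sum_r\big(H_{n,r}\chi_{r+1}+H_{n-1,r}\chi_r\big).\qedhere\]
\end{proof}

\section{Arbitrary matroids}\label{sec:main}
Fix an equivariant matroid $W\curvearrowright M$ of rank $d$ on a set $E$ of $m+d$ elements, and regard representations of $S_E\cong S_{m+d}$
as representations of $W$. This section is devoted to our main result.

\begin{theorem}\label{main}
For all $i>0$,
$$C^W_{M,i}\;\;\leq\sum_{b=1}^{\min(m,d-2i)}V[d+m-2i-b+1,\,b+1,\,2^{i-1}].$$
If $0<i<d/2$, then equality holds if and only if $M$ is uniform.
\end{theorem}

\begin{remark}
Taking dimensions shows that, for fixed rank and cardinality, the uniform matroid is the unique maximizer of the
coefficient of $t^i$ in the ordinary Kazhdan-Lusztig polynomial, for each $i$ with $0<i<d/2$.
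\end{remark}

\subsection{A double complex}
Let $\Sigma$ be the super vector space with even basis vectors $o,u$ and odd basis vectors $x_+,x_-$.
Let $\SL$ act trivially on $o$ and $u$ and in the standard way on $x_\pm$, so that $x_\pm$ has weight $\pm1$ and $Lx_-=x_+$.
Define three odd operators by
$$\sigma:o\mapsto x_+,\qquad \rho:x_-\mapsto o,\qquad \pi:u\mapsto x_+,$$
each of which kills the other three basis vectors. All three commute with $L$ and raise weights by 1.
The only nonzero product of two of them is $\sigma\rho=L$.

Let $\sigma_e$, $\rho_e$, and $\pi_e$ act on the factor of $\Sigma^{\otimes E}$ indexed by $e$. These operators and the group $W$ act with the Koszul sign rule,
so operators attached to different elements anticommute. The space $\Sigma^{\otimes E}$ has a basis of words.
The {\bf support} of a word is the set of positions at which it differs from $o$. Let $D_K$ be the span of the words with support $K$, and define
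$$T:=\bigoplus_{K\subset E}D_K\otimes y_K\IH(M),\qquad
\partial:=\sum_e\big(\sigma_e\otimes y_e+\rho_e\otimes1\big),\qquad p:=\sum_e\pi_e\otimes1.$$
Only independent sets contribute to $T$. The operators $\partial$ and $p$ preserve $T$ and commute with $W$, and $p^2=0=\partial p+p\partial$.
We also have $\partial^2=\sum_e\sigma_e\rho_e\otimes y_e=0$, because $y_ey_K=0$ for $e\in K$.

The group $\SL\times\SL$ acts on each summand of $T$. The first factor acts on $D_K$, and the second acts on $y_K\IH(M)$ with raising operator $\ell$,
by Theorem \ref{input}(1,2). We grade $T$ by the number $n$ of letters $u$ and by the weights $a$ and $b$ for the two factors.
Explicitly, $b=2k-d+|K|$ on $y_K\IH^k(M)$. With respect to $(n,a,b)$,
$$\text{$\partial$ has degree $(0,1,1)$}\qquad\text{and}\qquad\text{$p$ has degree $(-1,1,0)$.}$$
Both differentials commute with both raising operators. Let $X:=H(T,\partial)$, graded by $n$.

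The next lemma is an instance of the argument of Saito \cite{Sa} and Guill\'en and Navarro Aznar \cite{GN}
for polarized Hodge-Lefschetz modules. We give the proof in order to verify the signs.

\begin{lemma}\label{hodge}
The weights and raising operators induced on $X$ come from an action of $\SL\times\SL$ that preserves $n$ and commutes with $W$.
\end{lemma}

\begin{proof}
Let $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. If $x$ is a lowest weight vector of weight $-s$, then
$w$ takes $L^cx/c!$ to $(-1)^cL^{s-c}x/(s-c)!$. Give $\Sigma^{\otimes E}$ the inner product in which the words are orthonormal.
Since $wx_-=x_+$ and $wx_+=-x_-$, the adjoints of $\sigma_e$ and $\rho_e$ are
$$\sigma_e^*=-w^{-1}\rho_ew\qquad\text{and}\qquad\rho_e^*=w^{-1}\sigma_ew.$$
On $y_K\IH(M)$, put $(x,x'):=(-1)^k\langle x,wx'\rangle_{\bar K}$ for $x'\in y_K\IH^k(M)$.
By Theorem \ref{input}(1,2) and the formula for $w$, this is a positive definite inner product.
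If $e\notin K$ and $K\cup e$ is independent, let $\mu:y_K\IH(M)\to y_{K\cup e}\IH(M)$ be multiplication by $y_e$, and let $\iota$ be the inclusion
in the other direction. These maps are adjoint for the pairings of Theorem \ref{input}(2). Since $\mu$ preserves $k$ and $\iota$ raises it by 1,
their adjoints for the inner products are
$$\mu^*=w^{-1}\iota w\qquad\text{and}\qquad\iota^*=-w^{-1}\mu w.$$
It follows that $\partial^*=-(w,w)^{-1}\,\partial\,(w,w)$.

If $\partial\neq0$, then it is a highest weight vector of weight $(1,1)$ in $\operatorname{End}(T)$, so it generates a subrepresentation
$J\cong\R^2\boxtimes\R^2$. We have just seen that $\partial^*\in J$. The anticommutator is an equivariant map
$$\Sym^2J\;\cong\;\big(\Sym^2\R^2\boxtimes\Sym^2\R^2\big)\oplus\R\;\longrightarrow\;\operatorname{End}(T).$$
Since $\partial^2=0$, this map kills the highest weight vector of the first summand, so its image consists of invariants.
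In particular, $\partial\partial^*+\partial^*\partial$ commutes with $\SL\times\SL$. It also preserves $n$ and commutes with $W$,
and its kernel maps isomorphically to $X$.
\end{proof}

\begin{lemma}\label{concentrated}
The space $X$ is concentrated in weight $b=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{hodge}, it suffices to show that $X$ vanishes for $b>0$. Filter $T$ by the number of letters $x_+$.
The associated graded differential is $\sum_e\rho_e\otimes1$, which does not change the positions of the letters $u$ and $x_+$.
If we fix those positions, and their union is the independent set $S$, then the resulting summand is isomorphic to $G(M/\bar S)$.
By Lemma \ref{stalk}, its homology is a sum of copies of the spaces $I_F$, placed where $|K|=\rk F$.
There the coefficient of $t^k$ in $P_{M/F}(t)$ has weight $b=2k-\crk F\leq0$.
\end{proof}

Let $D_K(v,z)$ be the class of $D_K$, with the graded piece $(n,a)$ weighted by $v^nz^a$. We define an invariant $\sD$ by letting $\sD_M$ be the sum of
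$D_K(v,z)$ over the bases $K$ of $M$. Let $\sh_r$ be the invariant that is equal to $h_M$ if $\rk M=r$ and to zero otherwise, so that $\sh_0=\delta$.

\begin{proposition}\label{decomposition}
There are invariants $\sa_j(v)\geq0$, polynomial in $v$, such that
$$\sD*\sZ(-z)=\Pi\sum_{j\geq1}\chi_j\,\sa_j(v)+\sum_{r\geq0}(\chi_{r+1}+v\chi_r)\;\sh_r*\sP(v).$$
\end{proposition}

\begin{proof}
The differential $\partial$ preserves $n$ and $a-b$ and raises $b$ by 1. Weight the graded pieces of $T$ by $(-1)^bv^nz^{a-b}$ and take the
Euler characteristic. By Lemma \ref{concentrated} and Theorem \ref{input}(2,3),
$$\sum_nX_n(z)v^n=\sum_{K\text{ independent}}D_K(v,z)\otimes\sZ(-z)_{M/\bar K}=\big(\sD*\sZ(-z)\big)_M.$$

By Lemma \ref{hodge}, $(X,p)$ is a Lefschetz complex. To compute its homology, regard $T$ as a double complex with bidegree $(b,-n)$.
The total differential $\partial+p$ raises $b-n$ by 1 and preserves $a-b+n$.
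By Lemma \ref{concentrated}, the total cohomology is $H(X,p)$.
On the other hand, the cohomology of $\pi$ on the span of $u,x_+,x_-$ is spanned by $x_-$. By the K\"unneth formula, $H(T,p)$ is the part of $T$
that involves only the letters $o$ and $x_-$. It lies in degree $n=0$, and with the differential induced by $\partial$ it is the complex $G(M)$.
Hence $H(X,p)\cong H(G(M))$, compatibly with $W$ and with the gradings $b-n$ and $a-b+n$.

We now apply Lemma \ref{stalk}. If $\rk F=r$, then the tensor product of $h_{M|F}$ with the coefficient of $v^q$ in $\sP(v)_{M/F}$
appears in $H(G(M))$ in degree $(n,a,b)=(0,-r,-q)$. It therefore appears in $H(X,p)$ in degree $(q,-r,0)$.
Thus Lemma \ref{lefschetz}(2) applies, with $\sum_nH_{n,r}v^n=(\sh_r*\sP(v))_M$.
\end{proof}

\begin{remark}\label{boolean}
For a Boolean matroid of rank $k$, the left-hand side of Proposition \ref{decomposition} has dimension $\big((v+\chi_2)-\chi_2\big)^k=v^k$.
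The term with $r=0$ accounts for all of this, so every $\sa_j$ vanishes on Boolean matroids, as does $\sh_r$ for $r>0$.
\end{remark}

\subsection{Generating functions}
We next extract an inequality from Proposition \ref{decomposition}. For a partition $\la$ of $|K|$, let $V_K[\la]$ be the corresponding Specht module of $S_K$.

\begin{proposition}\label{bound}
If $0<i<d/2$, then
$$C^W_{M,i}\;\leq\;\sum_{j=1}^i(-1)^{j-1}\!\sum_{|K|=d-j}V_K[d-2i+1,2^{i-j},1^{j-1}]\;+\;(-1)^i\sum_{|K|=i}V_K[1^i],$$
where $K$ ranges over independent sets of $M$. Equality holds if $M$ is uniform.
\end{proposition}

\begin{proof}
Let $\Phi:=\sD*\sZ(-z)*\sQ(z)$. By Equation \eqref{ZQ},
\begin{equation}\label{Phi}
\Phi_M=\sum_{K\text{ independent}}(-z)^{|K|-d}D_K(v,z),
\end{equation}
while Proposition \ref{decomposition} and Equation \eqref{Ndef} give
\begin{equation}\label{Phi2}
\Phi=\Pi\sum_{j\geq1}\chi_j\;\sa_j(v)*\sQ(z)+\sum_{r\geq0}(\chi_{r+1}+v\chi_r)\;\sh_r*\big(\delta+(v+z)\sN\big).
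\end{equation}
For a power series $f$ in $v$ whose coefficients are Laurent polynomials in $z$, let $\kappa(f)$ be the coefficient of $z$ minus the coefficient of $z^{-1}$.
Then $\kappa$ kills every series that is invariant under $z\mapsto z^{-1}$. For $j\geq 1$, the value $\kappa(\chi_jz^k)$ is $1$ if $k=j$, is $-1$ if $k=-j$, and is $0$ otherwise.
We will compute $\kappa(\Phi/\Pi)$ in two ways.

We begin with Equation \eqref{Phi2}. We have
$$\frac{(\chi_{r+1}+v\chi_r)(v+z)}{\Pi}=\chi_r+\frac{z^{r+1}}{1+vz}.$$
If we multiply this by $\sN$ and apply $\kappa$, we get $\sN_r$; it comes from the first summand when $r>0$ and from the second when $r=0$. Hence
\begin{equation}\label{positive}
\kappa(\Phi/\Pi)=\frac{\sP(v)-\delta}{v}+\sum_{r\geq1}\sh_r*\sN_r(v)+\sum_{j\geq1}\sa_j(v)*\sQ_j.
\end{equation}
Both sums are nonnegative, by Lemma \ref{Npos} and Theorem \ref{input}(4). They vanish when $M$ is uniform: proper flats contribute nothing by
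Remark \ref{boolean}, and the flat $E$ contributes nothing because $\sN_r$ and $\sQ_j$ vanish on the empty matroid.
Put $q:=d-2i$. It remains to show that the coefficient of $v^{q-1}$ in $\kappa(\Phi_M/\Pi)$ is the right-hand side of the proposition.

For this we use Equation \eqref{Phi}. By Schur-Weyl duality for super vector spaces \cite{BR}, the multiplicity of $V_K[\la]$ in $D_K(v,z)$ is the hook Schur
function of $\la$ in one even variable $v$ and two odd variables $z^{\pm1}$. This vanishes if $\la_2>2$, and the factorization formula of \cite{BR}
evaluates it when $\la_1\geq2\geq\la_2$. For $|K|=k$, the result is
$$D_K(v,z)=(\chi_{k+1}+v\chi_k)\,V_K[1^k]\;+\;\Pi\sum_{s,c,j}v^{s-2}\chi_j\,V_K[s,2^c,1^{j-1}],$$
where $s\geq2$, $c\geq0$, $j\geq1$, and $s+2c+j-1=k$. We also have
$$\frac{\chi_{k+1}+v\chi_k}{\Pi}=\sum_{n\geq0}(-v)^n\chi_{k+1+n}.$$
Bases contribute nothing to $\kappa(\Phi_M/\Pi)$. An independent set of cardinality $k=d-j<d$ contributes $(-1)^{j-1}$ times the coefficient of
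$v^{q-1}\chi_j$ in $D_K(v,z)/\Pi$. In the second summand of $D_K(v,z)$, this forces $s=q+1$ and $c=i-j$.
In the first summand it forces $k+q=d-k$, that is $k=i$, and the sign is $(-1)^{d-i-1}(-1)^{q-1}=(-1)^i$.
\end{proof}

\begin{remark}
If $d=5$ and $M$ has $f_k$ independent sets of cardinality $k$, then Proposition \ref{bound} gives $\dim C^W_{M,2}\leq2f_4-2f_3+f_2$.
For $U_{1,5}$, this is $30-40+15=5=\dim V[2,2,2]$.
\end{remark}

\subsection{Proving the theorem}
Both sides of Theorem \ref{main} vanish when $i\geq d/2$, so we fix $0<i<d/2$ and keep the notation $q=d-2i$. Consider the partitions
$$\la^0:=[1^i],\qquad\la^s:=[q+1,2^{s-1},1^{i-s}]\quad(1\leq s\leq i),\qquad\la^{i+1+s}:=[q+1,2^i,1^s]\quad(s\geq0).$$
Note that $|\la^i|=d-1$ and $|\la^{i+1}|=d+1$. Let $\mathbb{S}_\la$ denote the Schur functor.
We apply \cite[Theorem 3.2]{EFW} to the degree sequence whose first difference is $q$, whose $(i+1)^{\text{st}}$ difference is 2, and whose other differences are 1.
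This gives a $\mathrm{GL}(\R^E)$-equivariant free resolution over $\Sym\R^E$ with terms
$$\cE_s:=\mathbb{S}_{\la^s}\R^E\otimes\Sym\R^E.$$
The module that it resolves is the sum of those irreducible constituents of $\cE_0$ whose partitions do not contain $\la^1$.
By the Pieri rule, these partitions have size at most $q+i=d-i$.

For $S\subset E$, let $\cE(S)$ be the weight space of $\cE$ for the indicator vector of $S$. Then
$$\cE_s(S)\cong\bigoplus_{K\subset S,\;|K|=|\la^s|}V_K[\la^s],$$
and {\em the complex $\cE(S)$ is exact whenever $|S|>d-i$}. Multiplication by the variables indexed by $E\smallsetminus S$ identifies $\cE(S)$ with a subcomplex of $\cE(E)$.
Consequently, for any simplicial complex $\Delta$ on $E$, the summands with $K\in\Delta$ form a subcomplex $\cE(\Delta)\subset\cE(E)$.
Let $\cK(S)$ be the kernel of $\cE_i(S)\to\cE_{i-1}(S)$.

\begin{lemma}\label{kernel}
If $|S|\geq d$, then $\cK(S)\cong C_{|S|-d,d,i}$ as representations of the symmetric group of $S$.
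\end{lemma}

\begin{proof}
The space $\cK(S)$ is a subrepresentation of $\cE_i(S)$ and a quotient of $\cE_{i+1}(S)$. By the Pieri rule, these two representations are multiplicity-free,
and their common constituents are the $V[\nu_1,\nu_2,2^{i-1}]$ with $\nu_1\geq q+1\geq\nu_2\geq2$.
None of these occurs in $\cE_{i-1}(S)$, because the $i^{\text{th}}$ row of $\la^{i-1}$ has length 1. So they all occur in $\cK(S)$.
Putting $\nu_2=b+1$ gives the sum in Equation \eqref{uniform}.
\end{proof}

From now on, let $\Delta$ be the complex of independent sets of $M$ of cardinality at most $d-1$.

\begin{lemma}\label{vanishing}
We have $H_s(\cE(\Delta))=0$ for all $s\leq i-2$.
\end{lemma}

\begin{proof}
The complex $\Delta$ is the independence complex of the truncation of $M$, so it is shellable. A shelling gives a filtration of $\cE(\Delta)$
in which each subquotient consists of the summands with $R\subset K\subset B$, for a facet $B$ and a subset $R\subset B$.
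This subquotient has a resolution
$$\cdots\to\bigoplus_{J\subset R,\;|J|=c}\cE(B\smallsetminus J)\to\cdots\to\bigoplus_{e\in R}\cE(B\smallsetminus e)\to\cE(B)$$
whose maps are signed inclusions. Indeed, the summand indexed by $K\subset B$ appears here tensored with the augmented chain complex of the simplex on
$R\smallsetminus K$, which is exact unless $R\subset K$.
If $c\leq i-2$, then $|B\smallsetminus J|=d-1-c>d-i$, so the $c^{\text{th}}$ term of the resolution is an exact complex.
The remaining terms contribute to the total complex only in degrees at least $i-1$. Thus no subquotient has homology in a degree $s\leq i-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The complex $\cE(\Delta)$ is stable under $W$ and lives in degrees $0\leq s\leq i$. The right-hand side of Proposition \ref{bound} is
$\sum_s(-1)^{i-s}\cE_s(\Delta)$. By Lemmas \ref{vanishing} and \ref{kernel},
$$C^W_{M,i}\;\leq\;H_i(\cE(\Delta))-H_{i-1}(\cE(\Delta))\;\leq\;H_i(\cE(\Delta))\;=\;\cK(E)\cap\cE_i(\Delta)\;\leq\;C_{m,d,i}.$$
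If $M$ is uniform, then $\cE_s(\Delta)=\cE_s(E)$ for all $s\leq i$, and all three inequalities are equalities.

Suppose that $M$ is not uniform. Then $m>0$, so $\cK(E)\neq0$. Being stable under $S_E$, the space $\cK(E)$ projects nontrivially to the summand of $\cE_i(E)$
indexed by any set of cardinality $d-1$. If one of these sets is dependent, then the last inequality is strict.
Otherwise $M$ is a paving matroid with at least one hyperplane of cardinality $h\geq d$. By \cite[Theorems 1.3 and 1.4]{KNPV}, the difference $C_{m,d,i}-C^W_{M,i}$
is then the sum, over all such hyperplanes, of the skew Specht modules of shape
$$[h-2i+1,(d-2i+1)^i]\,/\,[d-2i,(d-2i-1)^{i-1}],$$
and these are nonzero.
\end{proof}

\section{Related polynomials}\label{sec:related}
Let $U$ be the uniform matroid of rank $d$ on $E$. Its equivariant inverse Kazhdan-Lusztig polynomial was computed by Gao, Xie, and Yang
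\cite[Theorem 3.2]{GXY}: when $m>0$ and $i<d/2$, the coefficient of $t^i$ is $V[m+1,2^i,1^{d-2i-1}]$.

\begin{theorem}\label{related}
We have $Z^W_M(t)\leq Z^W_U(t)$ and $Q^W_M(t)\leq Q^W_U(t)$.
\end{theorem}

We prove the two statements separately, assuming as we may that $d>0$.

\subsection{The $Z$-polynomial}
Distinct flats of $M$ have no basis in common, and a basis of a proper flat of $M$ is a flat of $U$ of the same rank.
It therefore suffices to show that, for each proper flat $F$ of $M$ and each $i<\frac12\crk F$,
$$C^{W_F}_{M/F,i}\;\leq\sum_{K\text{ a basis of }M|F}C^{W_K}_{U/K,i}\qquad\text{in }\VRep(W_F).$$
When $i=0$, this says that a nonzero permutation representation contains the trivial one.
When $i>0$, define the spaces $\cK(S)$ with $\crk F$ in place of $d$. By Theorem \ref{main} and Lemma \ref{kernel}, the left-hand side is at most
$\cK(E\smallsetminus F)$, and the right-hand side is $\bigoplus_K\cK(E\smallsetminus K)$.
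The inclusions $\cK(E\smallsetminus F)\subset\cK(E\smallsetminus K)$ define a diagonal map from the former to the latter, which is injective and $W_F$-equivariant.\qed

\subsection{The inverse Kazhdan-Lusztig polynomial}
Throughout this argument we set $v=0$, so that only words in $o$ and $x_\pm$ remain.
Since $\cA\sQ=\sum_{j\geq1}\sQ_j\chi_j$, we need to show that $\cA\sQ_U-\cA\sQ_M$ is an $\SL$-character.

The invariant $\sX:=\sD*\sZ(-z)$ takes the value $X_0(z)$, which is an $\SL$-character. It is 1 on the empty matroid and 0 on all other Boolean matroids
(Remark \ref{boolean}). Since $\cA\Phi=\sX*\cA\sQ$, the difference $\cA\Phi_M-\cA\sQ_M$ is an $\SL$-character, and $\cA\Phi_U=\cA\sQ_U$.
It remains to show that $\cA(\Phi_U-\Phi_M)$ is an $\SL$-character.

Consider the span of the words in $o$ and $x_\pm$, graded by the cardinality of the support, with differential $\sum_e\rho_e$.
The words with independent support span a subcomplex, and the quotient $Y$ is a Lefschetz complex.
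We claim that $Y$ is exact in degrees less than $d$. To see this, fix the set $J$ of positions of $x_+$, with $|J|<d$.
The full complex is then the chain complex of a nonempty simplex, which is exact. The subcomplex is zero if $J$ is dependent;
otherwise it is the chain complex of the independence complex of $M/\bar J$, shifted so that its homology lies in degree $d$. The claim follows from the long exact sequence.

Thus $Y_k(z)=B_k(z)+z^{-1}B_{k-1}(z)$ for $k<d$. By Equation \eqref{Phi} and Lemma \ref{lefschetz}(1),
$$\Phi_U-\Phi_M=\sum_{k\leq d}(-z)^{k-d}Y_k(z)=Y_d(z)-z^{-1}B_{d-1}(z)=Y_d(z)-z^{-1}\alpha_{d-1}-\beta_{d-1}.$$
Applying $\cA$ leaves the $\SL$-character $\alpha_{d-1}$.\qed

\section{Equivariant log concavity}\label{sec:elc}
Let $OS^k$ be the degree $k$ part of the Orlik-Solomon algebra of $M$. Log concavity of the equivariant characteristic polynomial
\cite[Conjecture 5.3(1)]{GPY} is the assertion that $OS^{k-1}\otimes OS^{k+1}\leq OS^k\otimes OS^k$ for all $k$.
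It holds for uniform matroids \cite{GPY}, and it has been studied further in \cite{MMPR}.
The following example uses the free coextension, whose relation to independence complexes goes back to Brylawski \cite{Br}.

\begin{proposition}\label{counter}
There is a matroid of rank $16$ on $45$ elements, realizable over $\mathbb{Q}$, with an action of $W=(\Z/2)^{22}\rtimes S_7$ such that
$OS^{10}\otimes OS^{12}\not\leq OS^{11}\otimes OS^{11}$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the graph in which two vertices are joined by an edge $s$ and by seven paths of length 3, which we call pages.
It has 22 edges and 16 vertices, and $S_7$ acts by permuting the pages. Let $M'$ be the graphic matroid obtained by replacing each edge $e$ with a parallel pair $e',e''$,
and let the generators of $(\Z/2)^{22}$ swap these pairs. Let $M$ be the free coextension of $M'$ by an element $0$. It is realized by adding generic multiples of
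a new basis vector, indexed by $0$, to a realization of $M'$. Its dependent sets are the sets $C\cup0$ with $C$ dependent in $M'$, together with the sets of nullity at least 2 in $M'$.

Write $\omega_x$ for the generators of the Orlik-Solomon algebra, and put $f_x:=\omega_x-\omega_0$.
The relation attached to $C\cup0$ is the monomial $f_C$. The relation attached to a set $S$ of nullity at least 2 is a signed sum of the monomials
$f_{S\smallsetminus x}$, so it is redundant. Put $g^\pm_e:=f_{e'}\pm f_{e''}$. Then $OS$ has a basis of monomials, each obtained by choosing a forest of $\Gamma$,
choosing one of $g_e^\pm$ for each of its edges, and possibly multiplying by $\omega_0$.

Let $\varepsilon$ be the character of $W$ that is $-1$ on each of the 22 swaps and trivial on $S_7$.
If every swap negates a basis vector of $OS^k\otimes OS^{22-k}$, then that vector involves every $g^-_e$, and for degree reasons it involves nothing else.
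The multiplicity of $\varepsilon$ is therefore the dimension of the $S_7$-invariants in the span of the vectors $g^-_A\otimes g^-_B$,
where $(A,B)$ is a partition of the edges of $\Gamma$ into two forests with $|A|=k$.

The intersection of $A$ with each page is a subset of $\{1,2,3\}$. If two pages give the same subset, then exchanging them multiplies $g^-_A\otimes g^-_B$ by $(-1)^3$,
so the orbit of $(A,B)$ supports no invariant. If the seven subsets are distinct, then the orbit is free and does support an invariant.
Suppose that they are distinct and that $s\in A$. Since $A$ is a forest, they are exactly the seven proper subsets of $\{1,2,3\}$, so $|A|=1+9=10$.
This choice does partition $\Gamma$ into two forests. Symmetrically, if $s\in B$, then $|A|=12$.
Hence $\varepsilon$ occurs in $OS^{10}\otimes OS^{12}$ but not in $OS^{11}\otimes OS^{11}$.
\end{proof}

\end{document}
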